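\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmintro}{Theorem}
\newtheorem*{corintro}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{example}{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\Gamma}
\newcommand{\ii}{\mathrm i}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The type problem for the planar Ising model]{Bounded s-holomorphic functions and the type problem for the Ising model on arbitrary planar graphs}
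\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ferromagnetic Ising model on an infinite planar graph, assuming no symmetry, no bounds on degrees or couplings, and no criticality. We prove that the free and wired random cluster measures differ if and only if there are two s-holomorphic functions, independent at some edge, whose squares have bounded primitives. This happens if and only if the graph has a bounded s-embedding. We also prove a Liouville theorem on every s-embedding that covers the plane. Hence the free and wired measures agree on every such embedding, and no weighted graph has both a bounded and a plane-filling s-embedding. The criterion follows from a Schwarz lemma with absolute constants: in any finite domain, the influence of the boundary conditions on an edge is comparable to the value of an extremal problem for s-holomorphic functions.
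\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Consider the Ising model on an infinite planar graph $\G$ with couplings $J_e>0$ at inverse temperature $\beta>0$, and write
\[
x_e=\tanh(\beta J_e)=\tan(\theta_e/2),\qquad \theta_e\in(0,\pi/2).
\]
Its random cluster (or FK) representation has a smallest and a largest infinite volume limit: the free measure $\phi^0$ and the wired measure $\phi^1$. A basic problem is to decide whether they coincide, that is, whether the free Ising state is the average of the plus and minus states. The quantitative form of the problem is to estimate, for an edge $e$ in a finite domain $D$, the \emph{mixing rate}
\[
\Delta(D,e)=\phi^1_D(e\text{ is open})-\phi^0_D(e\text{ is open}).
\]
This quantity governs the near-critical behaviour of planar random cluster models~\cite{DM}. On the critical square lattice, Hongler and Smirnov~\cite{HoS} showed that it is asymptotically proportional to the inverse of the conformal radius of $D$ seen from $e$. The equality $\phi^0=\phi^1$ holds at all temperatures on amenable transitive graphs~\cite{Rao}, and fails on an interval of temperatures for hyperbolic lattices (see~\cite{HJL} and~\cite[Section~5.2]{Hut}). All these results depend on symmetries of the graph.

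One tool that needs no symmetry is s-holomorphicity. It was introduced by Smirnov~\cite{Smi} and Chelkak--Smirnov~\cite{CS} for critical square and isoradial lattices, together with a discrete primitive $H=\Im\int F^2dz$ of the square of an s-holomorphic function $F$. Cimasoni~\cite{Cim} extended both notions to arbitrary weighted graphs. He showed that a biperiodic model is critical exactly when it has a non-zero biperiodic s-holomorphic function. He also noted that $H$ is in general neither subharmonic nor superharmonic, so that the known way of drawing probabilistic conclusions from it breaks down. This leaves the question of what s-holomorphic functions say about the Ising model on a general graph.

The main progress since then is Chelkak's theory of s-embeddings~\cite{Che18,Che}, in which two s-holomorphic functions are used to draw the model as a tiling by tangential quadrilaterals. It has led to conformal invariance~\cite{Che,Par} and to strong crossing estimates~\cite{CW} for tilings of uniformly bounded geometry. The most general result of this kind that we know is due to Mahfouf~\cite{Mah}. He proves crossing estimates, which imply $\phi^0=\phi^1$, for tilings of the plane satisfying a Lipschitz condition \textsc{Lip} and a non-degeneracy condition \textsc{Exp-Fat}. These are sufficient conditions, and they force the model to be critical.

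For circle packings there is a dichotomy that needs no such hypotheses. By the theorem of He and Schramm~\cite{HS}, a triangulation of the open disc can be packed so as to fill the plane or so as to fill a disc, but not both. For bounded degrees, the second case occurs exactly when there are non-constant bounded harmonic functions~\cite{BS}. In this article we prove results of the same kind for the Ising model, with no assumption on the degrees or on the weights.

\subsection{Statement of the results}

Throughout, $\G$ is an infinite graph without loops, drawn in the plane in a locally finite way, all of whose faces are bounded by finite simple cycles. The weights $x_e\in(0,1)$ are arbitrary. An s-holomorphic function $X$ has a value $X(e)\in\R^2$ at each edge, and $H_X$ denotes the primitive of its square. An s-embedding consists of a map $S$ to $\C$ and a real function $Q$. We call it \emph{bounded} if $S$ and $Q$ are bounded, and \emph{plane-filling} if the image of $S$ is $\C$. The definitions are recalled in Section~\ref{sec:def}.

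Our first result characterizes the models for which $\phi^0\ne\phi^1$. (See Theorem~\ref{thm:type}.)

\begin{thmintro}
The following are equivalent.
\begin{enumerate}
\item The measures $\phi^0$ and $\phi^1$ on $(\G,x)$ are different.
\item There are s-holomorphic functions $X,Y$ such that $H_X$ and $H_Y$ are bounded and $X(e),Y(e)$ are linearly independent for some edge $e$.
\item $(\G,x)$ has a bounded s-embedding.
\end{enumerate}
\end{thmintro}

The equivalence of (i) and (ii) comes from an estimate in finite volume. Write $\wedge$ for the determinant on $\R^2$ and $\osc$ for the maximum minus the minimum, and set
\[
\cW(D,e)=\sup\big\{|X(e)\wedge Y(e)|\;:\;X,Y\text{ s-holomorphic in }D,\ \osc H_X\le1,\ \osc H_Y\le1\big\}.
\]
By the Schwarz lemma, the same extremal problem for holomorphic functions gives a constant divided by the conformal radius. The next theorem (Theorem~\ref{thm:schwarz}) thus extends the order of magnitude in the Hongler--Smirnov formula to all planar graphs and all temperatures.

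\begin{thmintro}
For every finite simply connected domain $D$, all weights, and every edge $e$ of $D$,
\[
\frac1{80}\,\cW(D,e)\;\le\;\frac{\Delta(D,e)}{\sin\theta_e+\cos\theta_e-1}\;\le\;2\,\cW(D,e).
\]
\end{thmintro}

In fact, the middle term is exactly the area of a polygon whose vertices are the values at $e$ of Smirnov's observables for Dobrushin boundary conditions (Proposition~\ref{prop:area}).

Our third result is a Liouville theorem (Theorem~\ref{thm:liouville}).

\begin{thmintro}
If $(\G,x)$ has a plane-filling s-embedding, then any two s-holomorphic functions with bounded primitives $H$ are proportional.
\end{thmintro}

\begin{corintro}
On every plane-filling s-embedding, $\phi^0=\phi^1$. No weighted graph has both a bounded and a plane-filling s-embedding.
\end{corintro}

So neither \textsc{Lip} nor \textsc{Exp-Fat} is needed for the equality of the two measures, and off-critical models are included. The corollary also gives an obstruction to the existence of full-plane s-embeddings, a problem raised in~\cite{Mah}: on $\Z^2$ there are weights, bounded away from $0$ and $1$ and forming an open set in the uniform norm, for which no s-embedding covers the plane.

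We do not prove that $\phi^0=\phi^1$ implies the existence of a plane-filling s-embedding, so the analogy with~\cite{HS} is incomplete on this point. Nor do we prove anything about scaling limits.

Several ingredients are borrowed. The observables are those of~\cite{Smi,CS}. The maximum principle for differences $H_X-H_Y$ is from~\cite{Che}, and we reprove it in a form that also counts saddles. The use of Kasteleyn signs and winding numbers to obtain embeddings is in the spirit of~\cite{KLRR}. Our arguments with nodal domains adapt those of Rad\'o~\cite{Rad} and of Bernstein~\cite{Ber}, the latter as corrected by Hopf~\cite{Hop} and Mickle~\cite{Mic}. We do not use the regularity theory of~\cite{CLR,Che}.

\subsection{Organisation of the article}

Section~\ref{sec:def} fixes the notation. In Section~\ref{sec:dob}, we prove the area formula and show that the mixing rate controls the determinant of any two Dobrushin observables. In Section~\ref{sec:schwarz}, we show that these observables dominate all s-holomorphic functions with bounded primitive, which gives the estimate in finite volume. Section~\ref{sec:type} deals with infinite graphs.

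%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The graphs and functions involved}
\label{sec:def}

This section collects known definitions and facts. Signs matter in what follows, so we fix them explicitly. The imaginary unit is written $\ii$.

\subsection{Quads and domains}

Join each face of $\G$ to the vertices on its boundary. This gives a simple bipartite graph. Its vertices are called \emph{primal} and \emph{dual}, its edges \emph{corners}, and its faces \emph{quads}. There is one quad for each edge $e$ of $\G$. We denote it by the same letter, and its centre by $z_e$.

A \emph{domain} $D$ is a finite simple graph whose faces are quads tiling a closed disc, together with a bipartition of its vertices into primal and dual ones and an angle $\theta_e\in(0,\pi/2)$ for each quad. The domains made of quads of $\G$ exhaust the plane, but we shall need others too. We number the $2n\ge4$ boundary corners of $D$ counterclockwise by integers modulo $2n$, and write $v_k$ for the vertex between the corners $k$ and $k+1$. The numbering is such that $v_k$ is primal for odd $k$.

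To \emph{glue a quad at $v_k$} is to attach a new quad along the corners $k$ and $k+1$. Then $v_k$ becomes an interior vertex, and a new vertex of the same type takes its place on the boundary.

\subsection{The propagation equation}

Across each corner, draw a smooth \emph{strand} joining the centres of the adjacent quads, oriented so that the primal vertex is on its right. Four strands meet at each $z_e$. They are alternately incoming and outgoing, and we draw them at right angles. A \emph{turn} $c\to c'$ is the passage from an incoming to an outgoing corner of a quad; it goes around one of the four vertices. A \emph{path} is a sequence of consecutive turns. Choose a continuous argument $a_c$ of the tangent vector along each strand. A path $\gamma$ from $c$ to $c'$ with total rotation angle $\rot(\gamma)$ has the sign
\[
\varepsilon(\gamma)=\exp\big(\tfrac{\ii}2(\rot(\gamma)+a_c-a_{c'})\big)\in\{\pm1\}.
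\]
A closed path that repeats no corner can be smoothed into a simple closed curve, so its sign is $-1$. For a turn in the quad $e$, set $U(c,c')=\varepsilon(c\to c')\cos\theta_e$ if it goes around a primal vertex, and $U(c,c')=\varepsilon(c\to c')\sin\theta_e$ otherwise.

\begin{definition}
An \emph{s-holomorphic function}, or \emph{solution} for short, is a real function $X$ on the corners such that $X_{c'}=\sum_{c\to c'}U(c,c')X_c$ for every outgoing corner $c'$ of every quad.
\end{definition}

Another drawing or another choice of arguments only multiplies the value at each corner by a fixed sign. The equation says that $X$ lies in the real kernel of the Kasteleyn operator of~\cite{Cim}. By~\cite[Section~4.2]{Cim}, this is equivalent to the usual definition of s-holomorphicity by projections.

We always draw a domain as the unit disc, with the strand of the corner $k$ crossing the circle radially at angle $\pi k/n$. Odd strands enter the disc and even ones leave it. On the circle we take $a_k=\pi k/n$ for even $k$ and $a_k=\pi k/n+\pi$ for odd $k$, so that $X_{k+2n}=-X_k$. A simple arc that enters radially at $k$ and leaves radially at $l$, where $k<l<k+2n$, has
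\begin{equation}\label{eq:rot}
\rot=\pi(l-k)/n-\pi .
\end{equation}
If this arc is a path, its sign is therefore $+1$. For a single quad $e$, these conventions give
\begin{equation}\label{eq:prop}
X_2=X_1\cos\theta_e-X_3\sin\theta_e,\qquad X_4=X_1\sin\theta_e+X_3\cos\theta_e .
\end{equation}
We fix such local conventions at each quad and set $X(e)=(X_1,X_3)$. Any two of the four values in~\eqref{eq:prop} can be prescribed, and they determine the other two. In particular, solutions extend uniquely when a quad is glued.

The matrix in~\eqref{eq:prop} is orthogonal, so reversing all strands gives an equivalent equation. This yields two symmetries. \emph{Reflection} of the disc exchanges odd and even corners and keeps the type of each vertex. \emph{Duality} exchanges primal and dual vertices and replaces $\theta_e$ by $\pi/2-\theta_e$. Both map solutions to solutions and preserve $|X(e)\wedge Y(e)|$.

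\subsection{The integral of the square, and s-embeddings}

Cut each quad into four triangles meeting at its centre. Given solutions $X$ and $Y$, define a continuous function $H_{X,Y}$, affine on each triangle, by
\begin{align*}
H_{X,Y}(v)-H_{X,Y}(w)&=X_cY_c,\\
H_{X,Y}(v')-H_{X,Y}(z_e)&=\pm\tfrac12\,U(c,c')\,(X_cY_{c'}+X_{c'}Y_c).
\end{align*}
In the first line, the corner $c$ joins the primal vertex $v$ to the dual vertex $w$. In the second, $c\to c'$ is the turn around $v'$ in the quad $e$, and the sign is $+$ if $v'$ is primal and $-$ if it is dual. By~\eqref{eq:prop}, these increments are consistent around each triangle. So $H_{X,Y}$ is well defined up to an additive constant. We write $H_X=H_{X,X}$, and note that
\[
H_X-H_Y=H_{X+Y,\,X-Y}.
\]
The function in~\cite[Section~4.4]{Cim} is $2H_X$, and the extension to the centres is from~\cite{Che}. Duality replaces $H_X$ by $-H_X$.

\begin{definition}[\cite{Che}]
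An \emph{s-embedding} is given by two solutions $Z,Z'$ such that $Z(e)\wedge Z'(e)>0$ for all $e$, and such that $S=H_Z-H_{Z'}+2\ii H_{Z,Z'}$ is injective. We then set $Q=H_Z+H_{Z'}$.
\end{definition}

Thus our s-embeddings are always proper and non-degenerate. For any two solutions $Z,Z'$, put $\cX=Z+\ii Z'$. The increment of $S$ along a corner $c$ is $\cX_c^2$, and by~\eqref{eq:prop} the triangle of the quad $e$ with side $c$ is mapped to a triangle of signed area
\begin{equation}\label{eq:tri}
\tfrac12|\cX_c|^2\,r_e,\qquad\text{where}\quad r_e=\sin\theta_e\cos\theta_e\;Z(e)\wedge Z'(e).
\end{equation}
So in an s-embedding, the sides of each quad are tangent to a circle of radius $r_e$. On the same triangle we have $dQ=\Re\big((\overline{\cX_c}/\cX_c)\,dS\big)$. Hence, on a plane-filling s-embedding, $Q$ is a $1$-Lipschitz function of $S$.

\subsection{The random cluster model}

We refer to~\cite{Gri} for the FKG inequality, the comparison of boundary conditions, and the other standard facts used below. Each quad $e$ of $D$ carries a primal edge, which is open ($\omega_e=1$) or closed. The parameters of the model are $p_e=2x_e/(1+x_e)$ and $q=2$.

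Call a pair $(i,j)$ \emph{admissible} if $i$ is odd, $j$ is even, and $i<j<i+2n$. Let $\phi^{ij}$ be the measure in which $v_i,v_{i+2},\dots,v_{j-1}$ are wired together and the other primal boundary vertices are free. Thus $\phi^{i,i+1}=\phi^0_D$ and $\phi^{i,i+2n-1}=\phi^1_D$.

A \emph{cap} is a short arc outside the disc leading from an even corner $k$ to the corner $k+1$ or $k-1$. Its sign is $+1$ in the first case and $-1$ in the second. The \emph{caps of $(i,j)$} are $k\to k+1$ for even $k\in(i,j)$, and $k\to k-1$ for even $k\in(j,i+2n)$. Given a configuration $\omega$, let the strands turn around the dual vertices in each open quad, and around the primal vertices in each closed quad. Together with the caps, they form a path $\gamma$ from $i$ to $j$ and some loops. The probability $\phi^{ij}(\omega)$ is proportional to
\begin{equation}\label{eq:loop}
\sqrt2^{\,\#\text{loops}}\;\prod_ey_e^{\omega_e},\qquad y_e=\frac{\sqrt2\,x_e}{1-x_e}.
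\end{equation}
We shall use that $\partial_{\theta_e}\log y_e=1/\kappa_e$, where $\kappa_e=\sin\theta_e+\cos\theta_e-1$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Dobrushin observables and the mixing rate}
\label{sec:dob}

In this section and the next one, we fix a domain $D$ and a quad $e$ of $D$. We write
\[
X\wedge Y=X(e)\wedge Y(e),\qquad A=\Delta(D,e)/\kappa_e .
\]
After a positivity lemma, we express $A$ through the observables that start at one given corner. We then show that $A$ also controls observables with no endpoint in common.

\subsection{A positivity lemma}

Fix a set of caps, possibly empty, no two of which share a corner. For a solution $X$ and odd $k$, define the \emph{source}
\[
\iota_k(X)=\begin{cases}X_k-X_{k-1}&\text{if $k-1\to k$ is a cap,}\\
X_k+X_{k+1}&\text{if $k+1\to k$ is a cap,}\\
X_k&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:pos}
The $n$ sources can be prescribed arbitrarily, and they determine the solution. Let $G_k$ have source $1$ at $k$ and $0$ at the other corners. Then $G_k\wedge G_l\ge0$ for odd $k<l<k+2n$. The inequality is strict if there are two paths with no common corner leading from $k$ and $l$ to the incoming corners of $e$.
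\end{lemma}

\begin{proof}
Let $T$ be the matrix, indexed by corners, whose entries are $U(c,c')$ for turns and the signs of the caps for caps. The equations read $X(I-T)=\iota$, where $\iota$ is extended by $0$. Every cycle of $T$ has sign $-1$. Hence $\det(I-T)$ is the sum of the absolute weights of all families of disjoint cycles, and it is at least $1$. This proves the first claim.

Let $c_1,c_3$ be the incoming corners of $e$. Then $G_k\wedge G_l$ is the minor of $(I-T)^{-1}$ with rows $k,l$ and columns $c_1,c_3$. By the path expansion of minors~\cite{Fom,Tal}, its product with $\det(I-T)$ is a sum over disjoint families consisting of cycles and of two paths $\gamma_k,\gamma_l$ from $k,l$ to $c_1,c_3$. The cycles contribute positive factors. So the sign of a term is $\varepsilon(\gamma_k)\varepsilon(\gamma_l)$ if $\gamma_k$ ends at $c_1$, and the opposite if it ends at $c_3$.

Follow $\gamma_k$, go straight through $z_e$, and follow $\gamma_l$ backwards. This is a simple arc from $k$ to $l$ in a slightly larger disc. By~\eqref{eq:rot}, we get $\rot(\gamma_k)-\rot(\gamma_l)=a_l-a_k-\pi$. At $z_e$ we have $a_{c_3}-a_{c_1}=\pi$. Therefore $\varepsilon(\gamma_k)/\varepsilon(\gamma_l)$ equals $1$ if $\gamma_k$ ends at $c_1$, and $-1$ otherwise. All terms are thus positive.
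\end{proof}

For a non-empty set of quads, the corners belonging to exactly one of them form a non-empty even subgraph of a simple bipartite graph. There are at least four such corners, and half of them are incoming. By Menger's theorem, there are two paths with no common corner from the boundary of $D$ to the incoming corners of any given quad. By Lemma~\ref{lem:pos}, evaluation at any quad therefore maps the space of solutions onto $\R^2$. In particular, \emph{the solutions that vanish at no corner are dense.}

\subsection{The area formula}

For admissible $(i,j)$, Smirnov's observable is
\[
X^{ij}_c=\phi^{ij}\big[\mathbf 1_{c\in\gamma}\;\varepsilon(\text{the part of $\gamma$ from $i$ to $c$})\big].
\]
It is a solution~\cite{Smi,CS}. To see this, condition on the configuration outside one quad. If $\gamma$ reaches that quad, then one of its outgoing strands leads to $j$. The other one returns to the unused incoming corner, with the sign of a cap. So it suffices to treat a single quad, where
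\[
X^{12}=(1,1,-x,x),\qquad X^{14}=(1,x^*,x^*,1),\qquad x^*=\tfrac{1-x}{1+x},
\]
and both satisfy~\eqref{eq:prop}.

By~\eqref{eq:rot}, the boundary values of $X=X^{ij}$ satisfy $|X_k|=\phi^{ij}(k\in\gamma)$, and
\begin{equation}\label{eq:bv}
X_i=X_j=1,\qquad
\begin{cases}X_k=X_{k+1}\ge0&\text{for even }k\in(i,j),\\
X_k=-X_{k-1}\ge0&\text{for even }k\in(j,i+2n).\end{cases}
\end{equation}
In the first case, $X_k$ is the probability that $v_k$ is joined by a dual path to $\{v_j,v_{j+2},\dots,v_{i+2n-1}\}$. It decreases when the interval $[i,j]$ is enlarged. In the second case, $X_k$ is the probability of the increasing event that $v_{k-1}$ is connected to the wired vertices. Reflection and duality map observables to observables, up to sign.

\begin{proposition}\label{prop:area}
For every odd $i$,
\[
A=\frac12\sum_{j=i+1,\,i+3,\,\dots,\,i+2n-3}X^{ij}\wedge X^{i,j+2}.
\]
\end{proposition}

\begin{proof}
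Let $X=X^{ij}$ and $Y=X^{im}$ with $j<m$, and let a dot denote $\partial_{\theta_e}$. For each quad, add the products $\dot X_cY_c$ over the outgoing corners and subtract them over the incoming ones. By~\eqref{eq:prop} and its derivative, the result is $X\wedge Y$ for the quad $e$, and $0$ for any other quad. Summing over the quads and using~\eqref{eq:bv}, we get
\begin{equation}\label{eq:der}
X\wedge Y=\sum_{k=i}^{i+2n-1}(-1)^k\dot X_kY_k=\sum_{k=j+1}^mY_k\;\partial_{\theta_e}\phi^{ij}(k\in\gamma).
\end{equation}
For $m=j+2$, this reads $X\wedge Y=(1+p')\dot p$, where $p=X_{j+2}$ and $p'=Y_j$.

Keep only the caps common to $(i,j)$ and $(i,j+2)$. Let $N$ and $N'$ be the total weights~\eqref{eq:loop} of the configurations in which the path from $i$ ends at $j$ and at $j+2$, respectively. The partition functions of $\phi^{ij}$ and $\phi^{i,j+2}$ are
\[
\mathcal Z_j=\sqrt2N+N',\qquad \mathcal Z_{j+2}=N+\sqrt2N',
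\]
while $p=N'/\mathcal Z_j$ and $p'=N/\mathcal Z_{j+2}$. Hence $1+p=\sqrt2\,\mathcal Z_{j+2}/\mathcal Z_j=2/(1+p')$, and
\[
X^{ij}\wedge X^{i,j+2}=2\,\partial_{\theta_e}\log(\mathcal Z_{j+2}/\mathcal Z_j)=\frac2{\kappa_e}\big(\phi^{i,j+2}[\omega_e]-\phi^{ij}[\omega_e]\big).
\]
The sum over $j$ telescopes.
\end{proof}

\subsection{Comparing observables}

We call the corners $i$ and $j$ the \emph{endpoints} of $\pm X^{ij}$.

\begin{lemma}\label{lem:ray}
If two observables $X,Y$ have a common endpoint, then $|X\wedge Y|\le2A$. Moreover, for every odd $i$ there are $j<m$ with $X^{ij}\wedge X^{im}\ge A/2$.
\end{lemma}

\begin{proof}
Let $j<l<m$, and use the caps of $(i,l)$, so that $X^{il}=G_i$. By~\eqref{eq:bv}, the sources of $X^{il}-X^{ij}$ are non-negative and supported in $(j,l)$. Those of $X^{im}-X^{il}$ are non-negative and supported in $(l,m)$. Lemma~\ref{lem:pos} gives $X^{il}\wedge X^{im}\ge0$ whenever $l<m$. It also gives $(X^{il}-X^{ij})\wedge(X^{im}-X^{il})\ge0$, that is,
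\[
X^{ij}\wedge X^{im}\le X^{ij}\wedge X^{il}+X^{il}\wedge X^{im}.
\]
With Proposition~\ref{prop:area}, this proves the first claim for a common odd endpoint. The case of an even one follows by reflection.

Now choose $j<m$ maximizing $w=X^{ij}\wedge X^{im}$. If $w=0$, then $A=0$. Otherwise, all the vectors $X^{il}(e)$ have coordinates in $[-1,1]$ in the basis $X^{ij}(e),X^{im}(e)$. So the triangles with vertices $0$, $X^{il}(e)$, $X^{i,l+2}(e)$, and their negatives, lie in a parallelogram of area $4w$. Their interiors are disjoint, since interior points of two triangles with indices $l<l'$ have a positive determinant. Hence $2A\le4w$.
\end{proof}

In the next lemma, $X^{pq}$ denotes the observable with odd endpoint $p$ and even endpoint $q$, with either sign.

\begin{lemma}\label{lem:split}
Let $p,p'$ be odd corners and $q,q'$ even corners, with $p'$ and $q'$ consecutive. Then
\[
X^{pq}(e)=\alpha X^{pq'}(e)+\alpha'X^{p'q}(e)\qquad\text{for some }\alpha,\alpha'\in[-1,1].
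\]
\end{lemma}

\begin{proof}
We first reduce to the case where the inequality of Lemma~\ref{lem:pos} is always strict. For odd $k$, glue a quad at $v_{k+1}$ and then a quad at $v_k$. Entering paths can go straight through these quads, but a path entering at $k+2$ can now also be diverted to the old corner $k$. If this is repeated often enough for all $k$, any two odd corners of the enlarged domain are joined by disjoint paths to any two odd corners of $D$, and hence to $e$. Now let the angles of the new quads tend to $0$ for those glued at dual vertices, and to $\pi/2$ for the others. With probability tending to one, all strands go straight through the new quads, so the observables converge to those of $D$. The conclusion of the lemma passes to this limit.

The claim is trivial if $p'=p$ or $q'=q$. Otherwise $p'$ and $q'$ lie on the same open arc between $p$ and $q$, and by duality we may assume that it is the wired arc. So we can write
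\[
a=X^{pq'}=X^{il},\qquad b=X^{pq}=X^{im},\qquad d=X^{p'q}=X^{hm},
\]
where $h,l\in(i,m)$ and $l=h\pm1$. Use the caps of $(i,l)$, so that $a=G_i$. The sources of $b$ in $(i,i+2n)$ are non-negative, and $\iota_{m-1}(b)\ge1$. Hence $a\wedge b>0$.

We claim that $\iota_k(d-b)\ge0$ for all odd $k\in(i,i+2n)$. If $k<l$, then $\iota_k(b)=0$ and $k\le h$. By~\eqref{eq:bv} and the relation $d_{k+2n}=-d_k$, we then have $d_k\ge0\ge d_{k-1}$. If $l<k<m$, then $k$ and $k+1$ lie in $[h,m]$, where $d\ge b$ by the monotonicity noted after~\eqref{eq:bv}. If $k>m$, both sources vanish. This proves the claim, and Lemma~\ref{lem:pos} gives $a\wedge(d-b)\ge0$. Thus
\[
0<a\wedge b\le a\wedge d.
\]
Reflection exchanges the roles of $a$ and $d$, so $|b\wedge d|\le|a\wedge d|$ as well. The lemma follows by Cramer's rule.
\end{proof}

\begin{proposition}\label{prop:all}
Any two observables $X,Y$ satisfy $|X\wedge Y|\le10A$.
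\end{proposition}

\begin{proof}
Choose observables $X,Y$ maximizing $W=|X\wedge Y|$. Say that a boundary corner has \emph{type~$X$} if it is an endpoint of an observable $X'$ with
\[
|X'\wedge X|\le2A,\qquad|X'\wedge Y|\ge W/2,
\]
and define \emph{type $Y$} symmetrically. Apply Lemma~\ref{lem:split} to $X$ and to two consecutive corners. Both observables on the right-hand side share an endpoint with $X$, so they satisfy the first inequality by Lemma~\ref{lem:ray}. At least one of them satisfies the second. Hence, of any two consecutive corners, at least one has type $X$. Likewise, at least one has type $Y$.

If no corner had both types, the types would alternate along the boundary. This is impossible, because the two endpoints of $X$ have type $X$ and opposite parities. So some corner has both types, with witnesses $X'$ and $Y'$, and $|X'\wedge Y'|\le2A$ by Lemma~\ref{lem:ray}. The identity
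\[
(X'\wedge Y)(Y'\wedge X)=(X'\wedge X)(Y'\wedge Y)-(X'\wedge Y')(X\wedge Y)
\]
now gives $W^2/4\le4A^2+2AW$. Hence $W\le(4+4\sqrt2)A\le10A$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A Schwarz lemma}
\label{sec:schwarz}

We now pass from observables to arbitrary solutions. The idea is that if two solutions $X$ and $Y$ agree at $e$, then $H_X-H_Y$ has a saddle there. This cannot happen when $H_Y$ is small and the boundary values of $H_X$ form a single step.

\subsection{Saddles}

Let $M$ be a solution that vanishes at no corner. A turn $c\to c'$ is \emph{negative} for $M$ if $U(c,c')M_cM_{c'}<0$. By~\eqref{eq:prop}, each quad contains an odd number of negative turns. The number $\nu_M(v)$ of negative turns around an interior vertex $v$ is odd too, because the closed path around $v$ has sign $-1$. In the next lemma, neighbours are taken in the triangulation, so they include centres of quads.

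\begin{lemma}\label{lem:saddle}
Let $P,M$ be solutions and $H=H_{P,M}$.
\begin{enumerate}
\item Every component of a set $\{H>\lambda\}$ or $\{H<\lambda\}$ meets the boundary of $D$.
\item If $P$ and $M$ vanish at no corner and $\nu_M(v)\ge3$, then $H-H(v)$ has alternating signs at four neighbours of $v$ in cyclic order, and also at four boundary vertices in cyclic order.
\end{enumerate}
\end{lemma}

\begin{proof}
By density, we may assume in (i) as well that $P$ and $M$ vanish nowhere. Consider a turn $c\to c'$ around an interior vertex $v$. If it is negative for exactly one of $P$ and $M$, then $P_cM_c$ and $P_{c'}M_{c'}$ have opposite signs. If it is negative for both, then these two products have the same sign, and $U(c,c')(P_cM_{c'}+P_{c'}M_c)$ has the opposite one. So $H-H(v)$ changes sign at least $\nu_P(v)+\nu_M(v)\ge2$ times along the neighbours of $v$.

By~\eqref{eq:prop}, the value of $H$ at the centre of a quad is the average of its values at the four vertices, with weights $\frac12\sin^2\theta$ for the primal ones and $\frac12\cos^2\theta$ for the dual ones. These four values are not all equal. Hence from every interior vertex or centre there are a strictly increasing and a strictly decreasing edge path to the boundary. This proves (i).

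In case (ii) there are at least four sign changes around $v$. From four alternating neighbours, continue to the boundary along increasing or decreasing paths, according to the sign. Paths of opposite signs are disjoint. So are two paths of the same sign, as otherwise they would enclose one of the others. The endpoints thus appear in the same cyclic order.
\end{proof}

\begin{lemma}\label{lem:rado}
Let $X,Y$ be solutions with $X(e)=Y(e)$, and normalize $H=H_X-H_Y$ to vanish on $e$. Then the boundary vertices cannot consist, in cyclic order, of a non-empty arc on which $H<0$, at most one further vertex, a possibly empty arc on which $H>0$, and at most one further vertex.
\end{lemma}

\begin{proof}
Suppose that they do. Glue a quad at each of the further vertices. The new boundary vertices belong only to the new quads, and each of these contains a vertex of the negative arc. So in the enlarged domain, no quad on which $H$ vanishes identically touches the boundary.

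Put $P=X+Y$ and $M=X-Y$. Let $\mathcal C$ be the component of $e$ in the set of quads on which $M$ vanishes identically, two quads being adjacent if they share a corner. Then $H=0$ on $\mathcal C$, so all vertices of $\mathcal C$ are interior. Suppose that $\mathcal C$ has $f$ quads, and that $b\ge4$ corners belong to exactly one of them. It has $2f+b/2$ corners in all, so by Euler's formula its number of vertices is at most
\[
1+f+b/2<f+b .
\]
Each of these $b$ corners also belongs to a quad outside $\mathcal C$. In that quad $M$ vanishes at no other corner, so these $b$ quads are distinct. By~\eqref{eq:prop}, we have $U(c,c')M_cM_{c'}>0$ for the two turns of such a quad that avoid the vanishing corner.

Now perturb $P$ and $M$ slightly so that they vanish nowhere. Each of the $f+b$ quads above then has a negative turn for $M$ around a vertex of $\mathcal C$. Hence some vertex $v$ of $\mathcal C$ has $\nu_M(v)\ge2$, and so $\nu_M(v)\ge3$. If the perturbation is small, $H-H(v)$ is still negative on the first arc and positive on the second. This contradicts Lemma~\ref{lem:saddle}(ii).
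\end{proof}

\subsection{The extremal problem}

\begin{proposition}\label{prop:hull}
If $Y$ is a solution with $\osc H_Y<1/8$, then $Y(e)$ lies in the convex hull of the vectors $\pm X^{ij}(e)$.
\end{proposition}

\begin{proof}
We may assume that $Y(e)\ne0$. All primitives are normalized to vanish at a fixed vertex of $e$, so $|H_Y|<1/8$.

\smallskip
\emph{Step 1: a continuous family.} Consider the square grid formed by the points $(i,j)$ with $i$ odd and $j$ even. Let $\Omega\subset\R^2$ be the union of its vertices, edges and squares all of whose vertices are admissible. This is the closed region between two staircases: the \emph{lower} one, with vertices on the lines $j-i=1$ and $j-i=3$, and the \emph{upper} one, with vertices on $j-i=2n-3$ and $j-i=2n-1$. Extend $(i,j)\mapsto X^{ij}$ to $\Omega$ by bilinear interpolation. Translation by $(2n,2n)$ changes the sign of this family.

Each member $X$ is a convex combination, with positive coefficients, of the $X^{ij}$ with $(i,j)\in I\times J$, where $I$ and $J$ have one or two elements. Call $v_k$ \emph{high} if $k$ is odd and $\max I\le k<\min J$. Call it \emph{low} if $k$ is even and $\max J\le k<\min I+2n$. By~\eqref{eq:bv}, $H_X$ takes a single value $\eta_1$ at the high vertices and a single value $\eta_0$ at the low ones. These values depend continuously on the point of $\Omega$. We claim that
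\begin{equation}\label{eq:gap}
\eta_1-\eta_0\ge1/4 .
\end{equation}
If $J=\{j\}$, the difference is $X_j^2=1$. If $J=\{j,j+2\}$, then $(X_j,X_{j+1},X_{j+2})$ is a convex combination of vectors $(1,-p,p)$ and $(p',p',1)$ with $p,p'\in[0,1]$, in which both kinds occur. Therefore
\begin{equation}\label{eq:three}
|X_{j+1}|\le\min(X_j,X_{j+2}),\qquad X_j+X_{j+2}\ge1,\qquad-X_{j+2}<X_{j+1}<X_j .
\end{equation}
So $\eta_1-\eta_0=X_j^2-X_{j+1}^2+X_{j+2}^2\ge1/4$.

\smallskip
\emph{Step 2: choice of a member.} The function $X\wedge Y$ is antiperiodic on $\Omega$, so it vanishes somewhere on every curve joining a point to its translate by $(2n,2n)$. By planar separation, its zero set contains a connected set that meets both staircases. On this set, consider the sign of $\eta_0+\eta_1$. Either it is non-positive at a point of the lower staircase, or it is non-negative at a point of the upper staircase, or it vanishes somewhere. By~\eqref{eq:gap}, we obtain a member $X$ with $X(e)=\lambda Y(e)$, $\lambda\in\R$, for which one of the following holds:
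\begin{itemize}
\item[(a)] $\eta_0\le-1/8$ and $\eta_1\ge1/8$;
\item[(b)] $\eta_0\le-1/8$ and $X$ is on the lower staircase;
\item[(c)] $\eta_1\ge1/8$ and $X$ is on the upper staircase.
\end{itemize}
It suffices to show that $|\lambda|>1$. Suppose not, and replace $Y$ by $\lambda Y$. Then $X(e)=Y(e)$, and still $|H_Y|<1/8$. Put $H=H_X-H_Y$. We shall glue quads until Lemma~\ref{lem:rado} gives a contradiction.

\smallskip
\emph{Step 3: case} (a). Here $H>0$ at the high vertices and $H<0$ at the low ones. If a quad with angle $\theta$ is glued at a dual vertex $v_k$, the new boundary value $X'_{k+1}$ is determined by
\begin{equation}\label{eq:glue}
X_{k+1}=X_k\sin\theta+X'_{k+1}\cos\theta .
\end{equation}
If $J=\{j,j+2\}$, then by~\eqref{eq:three} and the intermediate value theorem, we can glue a quad at $v_j$ so that $X'_{j+1}=-X_{j+2}$. If $I=\{i,i+2\}$, perform the reflected operation at $v_{i+1}$. Call the vertices so created \emph{exceptional}. At every boundary vertex $v_k$ that is not high, low or exceptional, one of two things now holds. Either $v_k$ is dual, lies between two high vertices, and $X_k=X_{k+1}$; or $v_k$ is primal, is adjacent to a low vertex, and $X_k=-X_{k+1}$.

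In the first case, glue a quad at $v_k$ with $\theta$ close to $\pi/2$. By~\eqref{eq:glue}, the value $X'_{k+1}=X_k(1-\sin\theta)/\cos\theta$ is as small as we wish. The new vertex $v'$ then satisfies
\[
H(v')=H(v_{k+1})-(X'_{k+1})^2+(Y'_{k+1})^2>0,
\]
however large the extension of $Y$ may be. In the second case, the dual operation gives a new vertex with $H(v')<0$. The boundary now consists of a positive arc and a negative arc, separated on each side by at most one exceptional vertex. This contradicts Lemma~\ref{lem:rado}.

\smallskip
\emph{Step 4: cases} (b) \emph{and} (c). They are exchanged by duality, so consider (b). Again $H<0$ at the low vertices. If $X=X^{i,i+3}$, add the same small positive multiple of $X^{i,i+1}-X^{i,i+3}$ to both $X$ and $Y$. This keeps the low vertices, the sign of $H$ there, and the equality $X(e)=Y(e)$. So we may assume that there is a single high vertex, and that one of $I,J$ has a single element. After the gluings of Step~3, $H$ is negative on the whole boundary, except possibly at the high vertex and at one exceptional vertex next to it. This contradicts Lemma~\ref{lem:rado}, with an empty positive arc.
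\end{proof}

\begin{theorem}\label{thm:schwarz}
For every domain $D$ and every quad $e$ of $D$, we have $A/2\le\cW(D,e)\le80A$.
\end{theorem}

\begin{proof}
By~\eqref{eq:bv}, the boundary values of $H_{X^{ij}}$ lie in an interval of length $1$. So $\osc H_{X^{ij}}\le1$ by Lemma~\ref{lem:saddle}(i), and the lower bound follows from Lemma~\ref{lem:ray}. If $\osc H_X\le1$ and $\osc H_Y\le1$, then $X(e)/\sqrt8$ and $Y(e)/\sqrt8$ lie in the convex hull of Proposition~\ref{prop:hull}. Proposition~\ref{prop:all} gives $|X\wedge Y|\le8\cdot10A$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The type problem}
\label{sec:type}

We return to the infinite graph $(\G,x)$. We first construct a bounded s-embedding when $\phi^0\ne\phi^1$, and then prove the Liouville theorem.

\subsection{Bounded s-embeddings}

\begin{theorem}\label{thm:type}
The following are equivalent.
\begin{enumerate}
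\item $\phi^0\ne\phi^1$.
\item There are solutions $X,Y$ on $\G$ with $H_X,H_Y$ bounded and $X(e)\wedge Y(e)\ne0$ for some~$e$.
\item $(\G,x)$ has a bounded s-embedding.
\end{enumerate}
\end{theorem}

\begin{proof}
As $D$ exhausts the plane, $\Delta(D,e)$ decreases to $\phi^1[\omega_e]-\phi^0[\omega_e]$. Since $\phi^1$ dominates $\phi^0$, statement (i) holds if and only if this limit is positive for some $e$. So (ii) implies (i) by Theorem~\ref{thm:schwarz}. Clearly (iii) implies (ii).

Assume (i), and fix $e_0$ for which the limit is positive. In each large domain $D$, Lemma~\ref{lem:ray} provides $X=X^{ij}$ and $Y=X^{im}$, with $j<m$, such that $X(e_0)\wedge Y(e_0)$ is bounded below by a positive constant independent of $D$.

We first show that the same is true at every quad. By~\eqref{eq:der},
\[
\kappa_e\;X(e)\wedge Y(e)=\Cov(\omega_e,F),\qquad F=\sum_{k=j+1}^mY_k\mathbf 1_{k\in\gamma},
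\]
where the covariance is taken under $\phi^{ij}$. The function $F$ is increasing and does not depend on $e$. Conditioning on $\omega_e$ and using the FKG inequality for the conditional measures, we get
\[
\Cov(\omega_{e'},F)\ge\frac{\Cov(\omega_{e'},\omega_e)\,\Cov(\omega_e,F)}{\operatorname{Var}(\omega_e)}.
\]
Let $e$ and $e'$ lie on the cycle bounding a face of $\G$. Again by FKG, $\Cov(\omega_{e'},\omega_e)$ is at least the mean of the conditional covariance given all other edges. This conditional covariance is non-negative. It equals a positive constant when the rest of the cycle is open and all other edges touching the cycle are closed, and the probability of this event is bounded below uniformly in $D$. Any edge is linked to $e_0$ by a finite chain of such pairs, which proves our claim.

Next, consider $S=H_X-H_Y+2\ii H_{X,Y}$ along the boundary of $D$. Its increment along the corner $k$ is $(-1)^{k+1}(X_k+\ii Y_k)^2$. By~\eqref{eq:bv}, two corners joined by a cap of both $(i,j)$ and $(i,m)$ give a segment that is run through back and forth. The corner $i$ gives the increment $2\ii$. The remaining corners $j,\dots,m$ give increments with non-positive imaginary part. So the winding number of the boundary curve around a generic point is at most $1$. By~\eqref{eq:tri}, no triangle has its orientation reversed by $S$. The images of the triangles thus have disjoint interiors.

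We have $|X|,|Y|\le1$. The functions $H_X$, $H_Y$ and $H_{X,Y}$ have uniformly bounded oscillation on the boundary, hence in $D$ by Lemma~\ref{lem:saddle}(i). Along a subsequence of domains, $X$ and $Y$ therefore converge to solutions $Z,Z'$ on $\G$ for which $S$ and $Q$ are bounded. In the limit, all triangles are non-degenerate and positively oriented, so $S$ is an open map. The images of the triangles still have disjoint interiors, so $S$ is injective. This proves (iii).
\end{proof}

\subsection{Plane-filling s-embeddings}

\begin{theorem}\label{thm:liouville}
Let $Z,Z'$ define a plane-filling s-embedding of $(\G,x)$. Then every solution $X$ with bounded $H_X$ is a linear combination of $Z$ and $Z'$, and any two such solutions are proportional.
\end{theorem}

\begin{proof}
We use $S$ to identify the plane with $\C$. For $\zeta\in\C$, let $Z_\zeta=\Re(\bar\zeta\cX)$, where $\cX=Z+\ii Z'$. Its primitive is
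\[
h_\zeta=H_{Z_\zeta}=\tfrac12\big(|\zeta|^2Q+\Re(\bar\zeta^2S)\big).
\]
For two unit vectors that are not collinear, the difference of these functions is a non-zero linear function of $S$. So the $\zeta$ for which $h_\zeta$ is bounded lie on one line, and it suffices to prove the first claim. Suppose, for a contradiction, that $H_X$ is bounded and that $X$ is not of the form $Z_\zeta$. Put
\[
\Phi_\zeta=H_X-h_\zeta .
\]
By Lemma~\ref{lem:saddle}(i), the sets $\{\Phi_\zeta>\lambda\}$ and $\{\Phi_\zeta<\lambda\}$ have no bounded component. We refer to this as the maximum principle.

\smallskip
\emph{Step 1: a stable saddle.} On each quad, $X$ agrees with a unique $Z_\zeta$, and $\zeta$ is not constant. So there is a vertex $v$ with three corners on which the restrictions of $X,Z,Z'$ are linearly independent. These corners divide the closed path around $v$ into three parts, whose signs have product $-1$. We can therefore choose $\zeta$ so that $M=X-Z_\zeta$ has a negative turn in each part. Avoiding countably many lines, we can also arrange that $X\pm Z_\zeta$ vanish at no corner. Normalize all primitives to vanish at $v$, and let $K=\sup|H_X|$. By Lemma~\ref{lem:saddle}(ii), $v$ has neighbours $w_1,\dots,w_4$ in cyclic order with
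\[
\Phi_\zeta(w_1),\ \Phi_\zeta(w_3)>0>\Phi_\zeta(w_2),\ \Phi_\zeta(w_4).
\]
These inequalities hold for all $\zeta$ in a non-empty open set $O$. After shrinking $O$, either the $\zeta$ with $\sup h_\zeta=+\infty$ are dense in $O$, or those with $\inf h_\zeta=-\infty$ are. By duality we may assume the former. Call $\zeta\in O$ \emph{good} if $\sup h_\zeta=+\infty$.

Fix a good $\zeta$. Replacing $\cX$ by $\bar\zeta\cX$, assume that $\zeta=1$. Write $S=s+\ii t$, $h=h_1$ and $\Phi=\Phi_1$. For real $\delta$,
\begin{equation}\label{eq:tilt}
\Phi_{1+\ii\delta}=\Phi-\delta t-\delta^2(h-s).
\end{equation}
The function $Q=2h-s$ is $1$-Lipschitz. For two points $z,z'$ with $\rho=h(z)-h(z')>0$, this gives
\[
s(z)-s(z')\ge\rho-\frac{(t(z)-t(z'))^2}{4\rho}.
\]
We shall use three consequences of this inequality.
\begin{itemize}
\item[(L1)] The function $h$ is non-decreasing in $s$.
\item[(L2)] For fixed $K'$, we have $s\le o(R^2)$ on $\{h\le K',\ |t|\le R\}$ as $R\to\infty$. (Take for $z$ a fixed point at which $h$ is arbitrarily large.)
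\item[(L3)] If $\inf h=-\infty$, then $s$ is bounded below on $\{h\ge-K,\ |t|\le R\}$.
\end{itemize}

\smallskip
\emph{Step 2: the positive components.} Fix $L\ge1$, and let $\Sigma$ be the strip $\{-R<t<LR\}$. We claim that for large $R$, each of $w_1,w_3$ is joined within $\Sigma$ to the top side of $\Sigma$ by a curve on which $\Phi>0$. Let $V$ be the component of $\{\Phi>0\}$ containing the point in question, and let $\mu=\sup_V\Phi$.

If $\mu=\infty$, then $\inf h=-\infty$ and $V$ contains a point where $h<-K$. By (L1), it contains the horizontal half-line to the left of this point. By (L3), it then contains all points of $\overline\Sigma$ with $s$ sufficiently negative, and the claim follows.

If $\mu<\infty$, then $h$ is bounded on $V$. Choose $z\in V$ with $\Phi(z)>\mu L/(L+1)$. For large $R$, the component $V_R$ of $V\cap\Sigma$ containing our point contains $z$ too. Suppose that $\Phi$ vanishes on the part of $\partial V_R$ that lies on the top side. Take $\delta=-\mu/((L+1)R)$. Then $\Phi-\delta t\le\mu L/(L+1)$ on all of $\partial V_R$: on the bottom side because $\Phi\le\mu$, and elsewhere because $\Phi=0$. By~\eqref{eq:tilt} and (L2),
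\[
\Phi_{1+\ii\delta}\le\mu L/(L+1)+o(1)\quad\text{on }\partial V_R .
\]
Moreover, $s$ is bounded above on $V_R$, and $\Phi_{1+\ii\delta}\to-\infty$ as $s\to-\infty$ in $V_R$. By the maximum principle, the same bound holds at $z$. For large $R$ this contradicts the choice of $z$, and the claim is proved. The same holds with top and bottom exchanged.

\smallskip
\emph{Step 3: the negative components.} Extend the two curves of Step~2 to $v$ along the edges $vw_1$ and $vw_3$, and make them simple. They meet only at $v$, since otherwise they would enclose a component of $\{\Phi<0\}$. Together with a segment of the top side, they form a Jordan curve that surrounds one of $w_2,w_4$, say $w$. Consequently, the component of $\{\Phi<0\}\cap\Sigma$ containing $w$ is bounded and stays away from the bottom side. Put $c=\frac12\min(|\Phi(w_2)|,|\Phi(w_4)|)$. By the maximum principle,
\begin{equation}\label{eq:arm}
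\text{$w$ is joined within $\Sigma$ to the top side by a curve on which $\Phi\le-c$.}
\end{equation}
Take $L=1$ and repeat the argument with top and bottom exchanged. The point surrounded this time is joined to the bottom side, so it is the other one of $w_2,w_4$. Thus for all large $R$, the components of $\{\Phi<0,\ |t|<R\}$ containing $w_2$ and $w_4$ are both bounded.

It follows that $h\le K$ on the components of $\{\Phi<0\}$ containing $w_2$ and $w_4$. Indeed, by (L1), a component containing a point with $h>K$ contains a horizontal half-line. We have proved the following, for every good $\zeta$:
\begin{equation}\label{eq:low}
\Phi_\zeta\ge-2K\quad\text{on the components of $\{\Phi_\zeta<0\}$ containing $w_2$ and $w_4$.}
\end{equation}

\smallskip
\emph{Step 4: tilting.} Fix $L>1+8K/c$. Within $O$, being good depends only on the direction of $\zeta$. So for large $R$ there is $\delta\in[c/(4R),\,c/(2R)]$ such that $1+\ii\delta$ is good. On the curve given by~\eqref{eq:arm} we have $|h|\le K$. By~\eqref{eq:tilt} and (L2),
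\[
\Phi_{1+\ii\delta}\le-c+c/2+o(1)<0
\]
along this curve. At its end on the top side, $\Phi_{1+\ii\delta}\le-Lc/4+o(1)<-2K$. This contradicts~\eqref{eq:low} for $\zeta=1+\ii\delta$.
\end{proof}

\begin{corollary}\label{cor:plane}
If $(\G,x)$ has a plane-filling s-embedding $S$, then $\phi^0=\phi^1$, and $(\G,x)$ has no bounded s-embedding. Moreover, for every domain $D$ of $\G$ and every quad $e$ of $D$,
\[
\Delta(D,e)\ge\frac{r_e}{100\,\operatorname{diam}S(D)} .
\]
\end{corollary}

\begin{proof}
The first sentence follows from Theorems~\ref{thm:type} and~\ref{thm:liouville}. The functions $H_Z$ and $H_{Z'}$ are equal to $(Q\pm\Re S)/2$, so they are $1$-Lipschitz in $S$. By~\eqref{eq:tri}, we get $r_e\le\sin\theta_e\cos\theta_e\,\cW(D,e)\operatorname{diam}S(D)$. Now apply Theorem~\ref{thm:schwarz}, and note that
\[
\frac{\kappa_e}{\sin\theta_e\cos\theta_e}=\frac2{1+\sin\theta_e+\cos\theta_e}>\frac45 .\qedhere
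\]
\end{proof}

\begin{example}
On $\Z^2$, take any weights that are close enough to $1$ in two opposite quadrants and close enough to $0$ in the other two. By the Peierls argument, each quadrant of the first kind contains an infinite open path, and each quadrant of the second kind contains an infinite dual path. By finite energy, there is then an edge $e$ such that, with positive probability, its endpoints lie in distinct infinite clusters of the configuration with $e$ removed. Given such a configuration, $e$ is open with probability $x_e$ under $\phi^0$, and with probability $2x_e/(1+x_e)$ under $\phi^1$ (see~\cite{HJL}). So $\phi^0\ne\phi^1$. All these models therefore have a bounded s-embedding and no plane-filling one, although the graph is recurrent. The type of an Ising model thus depends on its weights even when they are uniformly bounded away from $0$ and $1$.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

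\end{document}
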